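# Cutoff and optimal dissipation times for chaotic advection–diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a cutoff phenomenon for every mixing, chaotic, area-preserving $C^{1,\alpha}$ system on the two-torus, deterministic or random, as the diffusivity $\kappa$ tends to zero. If $\lambda$ is the Lyapunov exponent, a passive scalar loses its variance abruptly at time $|\log\kappa|/(2\lambda)$. A particle released at a typical point mixes abruptly in total variation at time $|\log\kappa|/\lambda$. No mixing rate is assumed, and the result holds on each chaotic component of an arbitrary area-preserving diffeomorphism, including the standard map. We also prove, in every dimension, that exponential mixing of a $C^{1,\alpha}$ system implies a dissipation time $O(|\log\kappa|)$. The best previous bound was $O(|\log\kappa|^2)$.

## 1. Introduction

We study the advection–diffusion equation and its pulsed version on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$:
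$$\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\qquad\qquad \theta_{n+1}=e^{\kappa\Delta}(\theta_n\circ f_n^{-1}).$$
Here $u$ is divergence-free and the $f_n$ are volume-preserving diffeomorphisms. Let $S_{j,k}$ be the solution operator from time $j$ to time $k$, and let $U_{j,k}$ be the same operator for $\kappa=0$. Put $S_n=S_{0,n}$ and $U_n=U_{0,n}$.

### Two problems and the previous results

**Does chaotic mixing have a cutoff?** Liang and West [LW] gave numerical evidence, in particular for the standard map, that the variance of a tracer has a cutoff as $\kappa\to0$, as finite Markov chains often do. Latora and Baranger [LB] observed numerically that coarse-grained entropy grows at the Kolmogorov–Sinai rate until it saturates.

Sharp dissipation times are known for linear toral maps [FW] and for certain piecewise affine expanding maps with constant stretching [ILN]. Iyer, Lu and Nolen [ILN] ask whether cutoff persists in their model when the stretching is not constant. The order $|\log\kappa|$, without matching constants, is known for:

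- Anosov maps [FNW] and contact Anosov flows [TZ];
- alternating shears [ELM];
- the Pierrehumbert flow [CIS], stochastic Navier–Stokes flows [BBP2], and random flows with negative-regularity mixing [ACF].

We know of no cutoff theorem for a general class of nonlinear chaotic systems.

**Does exponential mixing imply a logarithmic dissipation time?** The best general bound is $O(|\log\kappa|^2)$, due to Feng–Iyer [FI] and Coti Zelati–Delgadino–Elgindi [CDE]. Cooperman, Iyer, Rowan and Son [CIRS] refined it. They record that $O(|\log\kappa|)$ is expected for sufficiently regular flows but is unproved. The recent general criterion in [ACF] needs a stronger hypothesis, contraction in expectation of a negative Sobolev norm, which no deterministic flow satisfies.

### Setting for the cutoff theorem

Let $d=2$ and $0<\alpha\le1$. Let $\tau$ be an invertible ergodic transformation of a probability space $(\Omega,\mathbb P)$, with expectation $\mathbb E$. We allow either of two models.

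- **Flows:** $u^\omega(t+1,\cdot)=u^{\tau\omega}(t,\cdot)$ and $\mathbb E\int_0^1\|u(t)\|_{C^{1,\alpha}}dt<\infty$. Here $f_n$ denotes the flow map from time $n$ to $n+1$.
- **Maps:** $f_n=f^{\tau^n\omega}$ and $\mathbb E\log\|Df_0^{\pm1}\|_{C^\alpha}<\infty$.

Taking $\Omega$ to be a point gives the *deterministic case*: a time-periodic flow or a single map.

Write $f_{j,k}$ for the map from time $j$ to time $k$, in either order. The skew product $\Theta(\omega,x)=(\tau\omega,f_0x)$ preserves $\mu=\mathbb P\otimes\mathrm{Leb}$. By Oseledets' theorem, the $\Theta$-invariant limit
$$\lambda(\omega,x)=\lim_{n\to\pm\infty}|n|^{-1}\log\|Df_{0,n}(x)\|$$
exists $\mu$-almost everywhere. For $E\subset\Omega\times\mathbb T^2$, define the random sets $E_0=\{x:(\omega,x)\in E\}$ and $E_n=f_{0,n}E_0$. Let $\bar\varphi_E$ be the average of $\varphi$ over $E_0$.

**Definition.** A measurable set $E$ is a *chaotic component* if some positive power of $\Theta$ fixes $E$, the area $|E_0|$ is a constant $m>0$, the exponent $\lambda$ is a constant $\lambda_E>0$ on $E$, and for all smooth $\varphi,\psi$,
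$$\int_{E_n}(U_n\varphi-\bar\varphi_E)\,\psi\longrightarrow0\quad\text{in probability}.\tag{1}$$

In the deterministic case this is no restriction. Pesin's spectral decomposition theorem [P] states that $\{\lambda>0\}$ is, modulo a null set, a countable disjoint union of sets of positive area, each fixed by a power of $f$ that is Bernoulli on it. These sets are chaotic components.

In the random case, the whole space is a chaotic component whenever the system mixes almost surely and has a positive constant exponent. Examples are the Pierrehumbert flow [BCG], stationary 2D Navier–Stokes flows with the forcing of [BBP1], and the random standard map of [BXY, T].

### New results

Let $p_n(x,y)$ be the transition density of a diffusing particle in the environment $\omega$, so that $S_n\theta(y)=\int\theta(x)p_n(x,y)\,dx$. Divide $\mathbb T^2$ into square *cells* of side $1/\lceil\kappa^{-1/2}\rceil$. Let $\mathrm{Ent}_n(\omega,x)$ be the Shannon entropy of $p_n(x,\cdot)$ on this partition.

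**Theorem A (cutoff).** Let $\kappa\to0$ and $n/|\log\kappa|\to t\in(0,\infty)$.

**(a)** Let $\theta\in L^2(\mathbb T^2)$. For $Y=\{2t\lambda<1\}$,
$$\mathbb E\|S_n\theta-U_n\theta\|_{L^2(Y_n)}\to0.$$
For every chaotic component $E$ with $2t\lambda_E>1$,
$$\mathbb E\|S_n\theta-\bar\theta_E\|_{L^2(E_n)}\to0.$$

**(b)** For every chaotic component $E$, with convergence in $L^1(E,\mu)$,
$$\frac12\int\Big|p_n(x,y)-\frac{1_{E_n}(y)}m\Big|\,dy\longrightarrow\begin{cases}1,&t\lambda_E<1,\\0,&t\lambda_E>1.\end{cases}$$

**(c)** For every chaotic component $E$, $\ \mathrm{Ent}_n/|\log\kappa|\to\min\{t\lambda_E,1\}$ in $L^1(E,\mu)$.

**Corollary.** In the deterministic case, with no dynamical hypothesis, let $E$ range over Pesin's components. If $2t\lambda_E\ne1$ for all $E$, then
$$\lim_{\kappa\to0}\|S_n\theta\|_2^2=\|\theta\|_2^2-\sum_{E:\ 2t\lambda_E>1}\int_E|\theta-\bar\theta_E|^2 .$$

For bounded $\theta$ this follows by summing (a) over the components, and the general case follows by density. Thus all dissipation on the logarithmic time scale occurs in jumps.

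The standard map has positive metric entropy for all large parameters [O, S], so it has chaotic components. The limit above therefore has a nonzero jump for every nonconstant real-analytic $\theta$. This proves the cutoff observed by Liang and West on each chaotic component and identifies its time.

**Theorem B (dissipation time).** Let $d\ge2$. Consider a flow with $\sup_t\|u(t)\|_{C^{1,\alpha}}<\infty$, or maps with $\sup_n\|Df_n^{\pm1}\|_{C^\alpha}<\infty$. Stationarity is not assumed. Suppose that for some $C_0,\gamma_0>0$ and $q\ge0$,
$$|\langle U_{s,s+n}\varphi,\psi\rangle|\le C_0(1+s)^qe^{-\gamma_0n}\|\nabla\varphi\|_2\|\nabla\psi\|_2\tag{2}$$
for all integers $s,n\geq0$ and all mean-zero $\varphi,\psi\in H^1$. Then there is $C$ such that, for all small $\kappa$ and all mean-zero $\theta\in L^2$,
$$\|S_n\theta\|_2\le\tfrac12\|\theta\|_2\qquad\text{for }n\ge C|\log\kappa|.$$
If $q=0$, the same bound holds from every starting time.

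This order is optimal, since regular flows have dissipation time at least $c|\log\kappa|$ (see [CIRS]). Theorem B applies, for example, to the smooth autonomous exponential mixer on $\mathbb T^3$ of Jiang and Zhang [JZ].

**Scope.** Theorem A concerns fixed initial data and typical starting points. It does not give the worst-case mixing time, which is the one considered in [ILN], or the width of the cutoff window. Theorem B does not cover merely $C^1$ fields, and it does not give a $\kappa$-independent decay rate at large times.

### Method

We start from two ideas in Tenaglia's work on horseshoes for the random standard map [T]. First, he bounds a transition density from below by intersecting branches grown forward from the source with branches grown backward from the target [T, Appendix F]. Second, he combines hyperbolicity of the past and of the future by density estimates, so that their dependence need not be analysed [T, §8].

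In [T] the intersection argument runs for six steps at a fixed noise level. We run it for a time of order $|\log\kappa|$. The outcome, Proposition 5, is that a jump of size *independent of $\kappa$* in the middle of a trajectory can hardly be detected from its endpoints. Qualitative mixing then suffices.

To reach this time scale, we divide time into a bounded number of blocks on which the noise is a small perturbation. The same division, with a positivity argument, proves Theorem B. Lemma 3 uses an elementary case of the avalanche principle [GS]. Lemma 4 is a finite-time stable manifold lemma in the tradition of [P, BC].

## 2. Noisy trajectories on logarithmic time scales

Put $\sigma=\sqrt{2\kappa}$ and $N=\log(1/\sigma)$, so that $|\log\kappa|\sim2N$. In §§2–5 all times lie in $[-TN,TN]$ for an arbitrary fixed $T$. "With high probability" (w.h.p.) means with probability tending to one as $\sigma\to0$.

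Let $P_r$ be convolution with a smooth even probability density $\chi_r$ supported in the disc of radius $r$. We lift maps to $\mathbb R^2$ when convenient.

Let $W$ be a two-sided Brownian motion independent of $\omega$. For flows, let $F_n$ be the solution map of $dX=u\,dt+\sigma\,dW$ from time $n$ to $n+1$. For maps, let $F_n=f_n+\sigma(W_{n+1}-W_n)$. Define $F_{j,k}$ as we defined $f_{j,k}$. These maps preserve area, and $S_{j,k}\theta=\mathbf E_W[\theta\circ F_{k,j}]$.

Let $X_0$ be uniform and independent of $(\omega,W)$, and put $X_k=F_{0,k}X_0$. We write $\mathbf P,\mathbf E$ for the joint law. Area preservation gives **stationarity**: the law of $(\tau^k\omega,\,W_{k+\cdot}-W_k,\,X_k)$ does not depend on $k$.

Let $R_n$ be the oscillation of $W$ on $[n,n+1]$. There is $M(\omega)\ge e$ with $\Lambda:=\mathbb E\log M<\infty$ such that, with $M_n=M(\tau^n\omega)$,
$$\|DF_n^{\pm1}\|_\infty,\ [DF_n^{\pm1}]_\alpha\le M_n\quad\text{(also for }\sigma=0),$$
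$$\|F_n^{\pm1}-f_n^{\pm1}\|_\infty\le M_n\sigma R_n,\qquad\|DF_n^{\pm1}-Df_n^{\pm1}\|_\infty\le M_n(\sigma R_n)^\alpha,$$
$$\operatorname{Lip}\big(\mathbf E_W[\phi\circ F_n^{\pm1}]\big)\le M_n\sigma^{-1}\|\phi\|_\infty.\tag{3}$$
For maps these bounds are immediate. For flows, take $M=\exp(1+4\int_0^1\|\nabla u\|_{C^\alpha}dt)$. The first two lines follow from Grönwall's inequality. Estimate (3) follows from Bismut's formula
$$\nabla\mathbf E_W[\phi\circ F_0]=\sigma^{-1}\mathbf E_W\Big[\phi\circ F_0\int_0^1(DF_{0,t})^{\mathsf T}dW_t\Big]$$
and its time reversal. Note that $0\le\lambda\le\Lambda$.

For a parameter $0<c\le c_0:=\alpha/(30\Lambda)$, set
$$\ell=\lfloor cN\rfloor,\qquad L=e^{3\Lambda\ell}\le\sigma^{-\alpha/10}.$$
The interval $[-TN,TN]$ is covered by a bounded number of *blocks* of length $\ell$.

**Lemma 1.** W.h.p., for all $j,k$ with $|j-k|\le2\ell$,
$$\|DF_{j,k}\|_\infty,\ \|Df_{j,k}\|_\infty\le L,\qquad[Df_{j,k}]_\alpha\le L^3,$$
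$$\|F_{j,k}-f_{j,k}\|_\infty\le L^2\sigma,\qquad\|DF_{j,k}-Df_{j,k}\|_\infty\le\sigma^{\alpha/2}.$$

*Proof.* By Birkhoff's theorem, $\sum_{j\le i<k}\log M_i=\Lambda(k-j)+o(N)$ uniformly in $j\le k$. So w.h.p. each product of at most $2\ell$ consecutive $M_i$ is at most $L$. Also w.h.p. all $R_i\le N$. The chain rule and telescoping give the respective bounds $L$, $2\ell L^2$, $2\ell LN\sigma$ and $4\ell L^3\sigma^\alpha$. Finally, $L$ exceeds every fixed power of $N$. ∎

The next lemma shows that the noise does not move particles between components on this time scale, however irregular the components are.

**Lemma 2.** If $g$ is bounded and fixed by a positive power of $\Theta$, then uniformly in $n$,
$$\mathbf E\big|g(\tau^n\omega,X_n)-g(\Theta^n(\omega,X_0))\big|\to0.$$

*Proof.* First let $|n|\le\ell$. Both arguments of $g$ have law $\mu$, and by Lemma 1 their spatial coordinates are $o(1)$ apart w.h.p. Comparing $g$ with $P_rg$ bounds the expectation by $2\|g-P_rg\|_{L^1(\mu)}+o(1)$ for each $r$. Hence it tends to zero.

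In general, choose boundedly many times $0=n_0,\dots,n_J=n$ with gaps at most $\ell$. Telescope the quantities $(g\circ\Theta^{n-n_j})(\tau^{n_j}\omega,X_{n_j})$. By stationarity, each difference is of the form just treated, for one of the finitely many functions $g\circ\Theta^i$. ∎

Taking $g=\lambda$ gives $\lambda(\tau^n\omega,X_n)-\lambda(\omega,X_0)\to0$ in probability. Taking $g=1_{\Theta^nE}$ for a chaotic component $E$ gives $\mathbf E|1_{E_n}(X_n)-1_{E_0}(X_0)|\to0$. Therefore, uniformly in $0\le k\le n$,
$$\mathbb E\|S_{k,n}1_{E_k}-1_{E_n}\|_1\to0,\qquad\mathbb E\|S_k^*1_{E_k}-1_{E_0}\|_1\to0.\tag{4}$$

**Lemma 3.** Let $\lambda_0,\varepsilon,\eta>0$ and $Z=\{\lambda=\lambda_0\}$. There is $K\geq1$ with the following property for all small $\sigma$. Outside an event of probability $\eta$, if $(\omega,X_0)\in Z$, then for $0\le k\le TN$,
$$M_k,\ M_{-k-1}\le Ke^{\varepsilon k},\qquad K^{-1}e^{(\lambda_0-\varepsilon)k}\le\|DF_{0,\pm k}(X_0)\|\le Ke^{(\lambda_0+\varepsilon)k}.$$

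*Proof.* The bounds on $M$ follow from the integrability of $\log M$. For the derivative we treat positive times; negative times are symmetric. For $k\le c_0N$, the claim follows from the definition of $\lambda$ and the last estimate of Lemma 1, because all the norms are at least $1$.

For larger $k$, use blocks with $c=c_0\min\{1,\varepsilon/(5\Lambda)\}$. Put $B_j=DF_{j\ell,(j+1)\ell}(X_{j\ell})$. Stationarity and Lemmas 1 and 2 give, in probability on $Z$,
$$\ell^{-1}\log\|B_j\|\to\lambda_0,\qquad\ell^{-1}\log\|B_{j+1}B_j\|\to2\lambda_0$$
for each of the boundedly many $j$.

Since $|\det B_j|=1$, there are unit vectors $x_j,y_j$ with $B_j/\|B_j\|=y_jx_j^{\mathsf T}+O(\|B_j\|^{-2})$. The two limits force $|x_{j+1}\cdot y_j|=e^{-o(\ell)}$. Multiplying boundedly many such matrices gives $\log\|B_{j-1}\cdots B_0\|=\lambda_0j\ell+o(N)$.

An incomplete block changes the norm by a factor of at most $L$. So w.h.p. on $Z$, for all $k\ge c_0N$,
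$$\big|\log\|DF_{0,k}(X_0)\|-\lambda_0k\big|\le4\Lambda\ell+o(N)\le\varepsilon k.\qquad∎$$

## 3. Gluing a past to a future

Fix $\lambda_0>0$ and $0<\varepsilon\le\alpha\lambda_0/20$. Write $x\wedge y=\det(x,y)$. For $2\times2$ matrices $A,B$ with $|\det A|=1$ and a unit vector $\nu$,
$$\|BA^{-1}\|\le|B\nu|\,\|A\|+\|B\|\,|A\nu|.\tag{5}$$
Indeed, the coordinates of $A^{-1}y$ in the basis $\nu,\nu^\perp$ have absolute values $|y\wedge A\nu^\perp|$ and $|y\wedge A\nu|$.

Let $G_0,\dots,G_{b-1}$ be area-preserving diffeomorphisms of $\mathbb R^2$ with $\|DG_k^{\pm1}\|_\infty,[DG_k^{\pm1}]_\alpha\le Ke^{\varepsilon k}$. Put $G^k=G_{k-1}\circ\cdots\circ G_0$. Fix a unit vector $v$ and set $w(z)=DG^b(z)^{-1}v$. Call $z$ *good* if
$$K^{-1}e^{(\lambda_0-\varepsilon)k}\le\|DG^k(z)\|\le Ke^{(\lambda_0+\varepsilon)k}\quad(0\le k\le b),\qquad|w(z)|\ge K^{-1}\|DG^b(z)\|.$$
Pull back the straight line through $G^bz$ in the direction $v$:
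$$\gamma_z(s)=(G^b)^{-1}\Big(G^bz+\frac{sv}{|w(z)|}\Big),\qquad\gamma_z'(s)=\frac{w(\gamma_z(s))}{|w(z)|}.\tag{6}$$
The vector $\nu=\gamma_z'(0)$ has length one. For good $z$,
$$|G^b\gamma_z(s)-G^bz|\le K^2|s|e^{-(\lambda_0-\varepsilon)b}.\tag{7}$$

**Lemma 4.** There are $C,s_0>0$, depending only on $K,\varepsilon,\alpha,\lambda_0$, such that every good $z$ satisfies:

1. $|DG^k(z)\nu|\le Ce^{-(\lambda_0-4\varepsilon)k}$ for $0\le k\le b$;
2. $|\gamma_z'(s)-\nu|\le C|s|^\alpha\le\frac12$ for $|s|\le s_0$.

*Proof.* Put $A_k=DG^k(z)$ and $\rho_k=|A_k\nu|$. Choose unit vectors $\xi_k$ with $|A_k\xi_k|=\|A_k\|^{-1}$. Every $y$ satisfies $|\xi_k\wedge y|\le|A_ky|/\|A_k\|$. Hence
$$|\xi_k\wedge\xi_{k+1}|\le\frac{Ke^{\varepsilon k}}{\|A_k\|\|A_{k+1}\|},\qquad|\xi_b\wedge\nu|\le\frac K{\|A_b\|^2}.$$
The sine of the angle is a metric on lines, so summing gives $|\xi_k\wedge\nu|\le Ce^{-(2\lambda_0-3\varepsilon)k}$. Since $\rho_k\le\|A_k\|^{-1}+\|A_k\||\xi_k\wedge\nu|$, part 1 follows.

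For $j\le k$, inequality (5), part 1 and $\rho_j\ge\|A_j\|^{-1}$ give
$$\|A_jA_k^{-1}\|\le\frac{\rho_j}{\rho_k}\big(\rho_k\|A_k\|+\rho_k^2\|A_j\|^2\big)\le Ce^{10\varepsilon k}\frac{\rho_j}{\rho_k}.\tag{8}$$

Put $\gamma_k=G^k\circ\gamma_z$ and $\Delta_k=\gamma_k'(s)-\gamma_k'(0)$. Then $\Delta_b=0$. Differentiating $\gamma_k=G_k^{-1}\circ\gamma_{k+1}$ gives $\Delta_k=A_kA_{k+1}^{-1}\Delta_{k+1}+\mathcal E_k$, where
$$\mathcal E_k=\big[DG_k^{-1}(\gamma_{k+1}(s))-DG_k^{-1}(\gamma_{k+1}(0))\big]\gamma_{k+1}'(s).$$
Thus $\Delta_j=\sum_{k=j}^{b-1}A_jA_k^{-1}\mathcal E_k$.

Suppose that $|\gamma_k'|\le2\rho_k$ between $0$ and $s$, for all $k$. Using $\rho_{k+1}\le Ke^{\varepsilon k}\rho_k$ and part 1,
$$|\mathcal E_k|\le Ke^{\varepsilon k}(2|s|\rho_{k+1})^\alpha\,2\rho_{k+1}\le C|s|^\alpha\rho_ke^{(6\varepsilon-\alpha\lambda_0)k}.$$
Since $16\varepsilon<\alpha\lambda_0$, (8) yields $|\Delta_j|\le C|s|^\alpha\rho_j$. Choose $s_0$ with $Cs_0^\alpha\le\frac12$. For $|s|\le s_0$ the supposition then improves to $|\gamma_k'|\le\frac32\rho_k$, so by continuity it holds on all of $[-s_0,s_0]$. The case $j=0$ is part 2. ∎

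**Proposition 5 (gluing).** Let $Z=\{\lambda=\lambda_0\}$ and $\eta>0$. There are $r,k_0,\sigma_0>0$ such that the following holds for $\sigma<\sigma_0$ and $|h|\le r$. Let $i<k<j$, with $a=k-i$ and $b=j-k$ in $[k_0,TN]$. Let $\Psi:\mathbb T^2\times\mathbb T^2\to[0,1]$ be continuous and depend measurably on $\omega$. Then
$$\mathbf E\big[1_Z(\tau^k\omega,X_k)\,\Psi\big(X_i,F_{k,j}(X_k+h)\big)\big]\le\mathbf E\,\Psi(X_i,X_j)+\eta+\mathbb E\operatorname{osc}\Psi .$$
Here $\operatorname{osc}\Psi$ is the supremum of $|\Psi(x,y)-\Psi(x',y')|$ over
$$|x-x'|\le e^{-(\lambda_0-\varepsilon)a},\qquad|y-y'|\le e^{-(\lambda_0-\varepsilon)b}.$$

*Proof.* By stationarity, take $k=0$. Let $v$ be an independent uniform unit vector. We apply Lemma 4 to the forward maps $F_0,\dots,F_{b-1}$ and to the backward maps $F_{-1}^{-1},\dots,F_{-a}^{-1}$. Superscripts $+$ and $-$ distinguish the two.

*Step 1: the good set.* Let $\mathcal G=\mathcal G(\omega,W,v)$ be the set of $z$ such that $z$ is backward good, $z+h$ is forward good, and
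$$\|A^+(A^-)^{-1}\|\ge\|A^+\|+\|A^-\|,\qquad A^\pm:=DF_{0,\pm k_0}(z).\tag{9}$$
Set $\mathcal G=\emptyset$ if the bounds on $M$ in Lemma 3 fail. This set is closed and $\mathbb Z^2$-periodic. We choose the constants so that
$$\mathbf P\big((\omega,X_0)\in Z,\ X_0\notin\mathcal G\big)\le\eta/2.\tag{10}$$

First choose $K$ large. Lemma 3 applies to each of the uniform points $X_0$ and $X_0+h$. Each condition on $|w^\pm|$ fails with probability at most $1/K$ over $v$.

Next choose $k_0$ so large that the bound in Lemma 4(1) at time $k_0$ is at most $\frac12$. For $\sigma=0$ and $k_0\to\infty$, the two sides of (9) grow at rates $2\lambda_0$ and $\lambda_0$, in probability on $Z$. So for large fixed $k_0$ and small $\sigma$, (9) fails on $Z$ with small probability.

Finally, $\mathbb E|Z_0\setminus(Z_0-h)|$ is small when $r$ is small. A union bound gives (10). We will decrease $r$ further, independently of $a,b,\sigma$.

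*Step 2: transversality.* Fix $(\omega,W,v)$ and $z\in\mathcal G$. Let $\nu^-$ and $\nu^+$ be the initial tangents of $\gamma_z^-$ and $\gamma_{z+h}^+$. We have $|A^-\nu^-|\le\frac12$, so (5) and (9) imply $|A^+\nu^-|\ge1$. On the other hand, $|DF_{0,k_0}(z+h)\nu^+|\le\frac12$.

The $C^\alpha$ norm of $DF_{0,k_0}$ is at most some $C'=C'(K,\varepsilon,k_0)$. Thus, for both signs,
$$\tfrac12\le C'\big(r^\alpha+|\nu^-\pm\nu^+|\big).$$
For small $r$ this gives $|\nu^-\wedge\nu^+|\ge\beta$, with $\beta>0$ depending only on $C'$.

*Step 3: the intersection.* Put
$$\Gamma_z(s_-,s_+)=\gamma_z^-(s_-)-\gamma_{z+h}^+(s_+).$$
Then $\Gamma_z(0)=-h$, and $V=D\Gamma_z(0)$ satisfies $\|V^{-1}\|\le2/\beta$. By Lemma 4(2), $\|V^{-1}D\Gamma_z-I\|\le\frac12$ on a disc of uniform radius $s_1\le s_0$. In particular $\Gamma_z$ is injective on that disc.

Require $16r/\beta\le s_1$. Then $\mathrm{id}-V^{-1}\Gamma_z$ is a contraction of the closed disc of radius $4r/\beta$ into itself. So $\Gamma_z$ has a unique zero $(s_-,s_+)$ there. Define
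$$H(z)=\gamma_z^-(s_-)=\gamma_{z+h}^+(s_+).$$
By uniqueness, $H$ is continuous on $\mathcal G$ and commutes with integer translations. For small $r$, (7) gives
$$|F_{0,-a}H(z)-F_{0,-a}z|\le e^{-(\lambda_0-\varepsilon)a},\qquad|F_{0,b}H(z)-F_{0,b}(z+h)|\le e^{-(\lambda_0-\varepsilon)b}.\tag{11}$$

*Step 4: $H$ is injective.* Suppose $H(z)=H(\tilde z)=z'$. By (6) and Lemma 4(2), both $|w^-(z')|/|w^-(z)|$ and $|w^-(z')|/|w^-(\tilde z)|$ lie in $[\frac12,\frac32]$. So $|w^-(z)|/|w^-(\tilde z)|\le3$.

The images of $z,z',\tilde z$ under $F_{0,-a}$ lie on one line of direction $v$. Hence (6) gives $\tilde z=\gamma_z^-(s_-')$ with $|s_-'|\le|s_-|+3|\tilde s_-|$. In the same way, $\tilde z+h=\gamma_{z+h}^+(s_+')$ with $|s_+'|\le|s_+|+3|\tilde s_+|$.

Therefore $|(s_-',s_+')|\le s_1$ and $\Gamma_z(s_-',s_+')=-h=\Gamma_z(0)$. It follows that $s'_\pm=0$ and $\tilde z=z$. By periodicity, $H$ is also injective on the torus.

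*Step 5: the Jacobian.* Put $q^-=v\wedge F_{0,-a}$ and $q^+=v\wedge F_{0,b}$. These functions are constant along the curves $\gamma^-$ and $\gamma^+$ respectively, so
$$q^-(H(z))=q^-(z),\qquad q^+(H(z))=q^+(z+h).$$
Area preservation gives $dq^\pm(y)=w^\pm\wedge y$, up to sign. For small $r$, the vectors $w^\pm(H(z))$ are transverse, by Step 2 and Lemma 4(2). By the inverse function theorem, $H$ is locally the restriction to $\mathcal G$ of a $C^1$ diffeomorphism, with
$$|\det DH(z)|=\frac{|w^-(z)\wedge w^+(z+h)|}{|w^-(H(z))\wedge w^+(H(z))|}=\frac{|\nu^-\wedge\nu^+|}{|(\gamma_z^-)'(s_-)\wedge(\gamma_{z+h}^+)'(s_+)|}.$$
For small $r$ this is at least $(1+\eta/2)^{-1}$.

Let $g(z)=\Psi(F_{0,-a}z,F_{0,b}z)$. By (11), injectivity and a change of variables on the torus,
$$\int_{\mathcal G}\Psi\big(F_{0,-a}z,F_{0,b}(z+h)\big)dz\le\int_{\mathcal G}g\circ H+\operatorname{osc}\Psi\le\int_{\mathbb T^2}g+\frac\eta2+\operatorname{osc}\Psi.$$
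Take expectations and use (10). ∎

## 4. After the cutoff

Let $E$ be a chaotic component. We apply Proposition 5 with $\lambda_0=\lambda_E$, so that $E_k\subset Z_k$. We need two observations.

First, (1) extends to bounded $\varphi$ depending measurably on $\omega$, by approximation in $L^1(\mu)$ with finite sums $\sum1_{\Omega_i}(\omega)\varphi_i(x)$. In particular, each of the finitely many sets $\Theta^kE$ is a chaotic component.

Second, because there are finitely many of these sets, for each $\eta>0$ and all small $r$,
$$\sup_k\mathbb E\|P_r1_{E_k}-1_{E_k}\|_1\le\eta.\tag{12}$$

**Proposition 6.** Let $\theta$ depend measurably on $\omega$, with $0\le\theta\le1_{E_0}$. If $\liminf\lambda_En/N>1$, then
$$\mathbb E\|S_n\theta-\bar\theta_E1_{E_n}\|_1\to0.$$

*Proof.* Choose $\varepsilon$ so small that $\liminf(\lambda_E-\varepsilon)n/N>1$. Given $\eta$, take $r,k_0$ from Proposition 5. Decrease $r$ so that (12) holds and $\mathbb E\|P_r\theta-\theta\|_1\le\eta$.

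Next fix $k\ge k_0$, independent of $\sigma$, such that
$$\operatorname{Lip}(P_r\theta)\,e^{-(\lambda_E-\varepsilon)k}\le\eta,\qquad\mathbb E\|P_rU_k\theta-\bar\theta_EP_r1_{E_k}\|_1\le\eta.$$
The second bound holds for large $k$ by (1) with $\psi=\chi_r(\cdot-z)$ and dominated convergence in $z$.

Let $\mathcal A=\{S_n\theta<\bar\theta_E1_{E_n}\}$ and
$$\Psi(x,y)=P_r\theta(x)\cdot S_{n-1,n}^*1_{\mathcal A}(y).$$
By (3),
$$\mathbb E\operatorname{osc}\Psi\le\eta+\mathbb E\min\{1,M\sigma^{-1}e^{-(\lambda_E-\varepsilon)(n-1-k)}\}=\eta+o(1).$$
Apply Proposition 5 at the times $0,k,n-1$ and average over $h$ with density $\chi_r$. Then replace $P_r\theta$ by $\theta$ on both sides. This gives
$$\mathbb E\int_{\mathcal A}S_{k,n}P_r(1_{E_k}S_k\theta)\le\mathbb E\int_{\mathcal A}S_n\theta+4\eta+o(1).$$

Since $k$ is fixed, $S_k\theta\to U_k\theta=1_{E_k}U_k\theta$ in $L^1(\mu)$. So $P_r(1_{E_k}S_k\theta)$ is within $2\eta+o(1)$ of $\bar\theta_E1_{E_k}$ in $L^1(\mu)$. Using (4) and the $L^1$ contractivity of $S_{k,n}$, we obtain
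$$\mathbb E\int(\bar\theta_E1_{E_n}-S_n\theta)_+\le6\eta+o(1).$$
The two functions have the same integral, and $\eta$ is arbitrary. ∎

**Proof of the second assertion of A(a).** By linearity and density, assume $0\le\theta\le1$. Proposition 6 applies to $\theta1_{E_0}$, because $\lambda_En/N\to2t\lambda_E>1$. The remainder satisfies
$$0\le S_n(\theta1_{E_0^c})\le1-S_n1_{E_0},$$
which tends to zero in mean on $E_n$ by (4). Boundedness upgrades $L^1$ convergence to $L^2$ convergence. ∎

**Proof of A(b) for $t\lambda_E>1$.** Put $k=\lfloor n/2\rfloor$, so that $k/N\to t$. Choose $\varepsilon$ with $(\lambda_E-\varepsilon)t>1$. Given $\eta$, choose $r$ satisfying Proposition 5 and (12). Set
$$\pi(x,y)=m^{-1}1_{E_0}(x)1_{E_n}(y),\qquad\mathcal A=\{p_n<\pi\}\subset\mathbb T^2\times\mathbb T^2.$$
The integral over $E$ of the total variation distance equals $\mathbb E\int_{\mathcal A}(\pi-p_n)$.

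Use the noise in the first and last steps to define
$$\Psi(x,y)=\mathbf E_W1_{\mathcal A}(F_0^{-1}x,F_{n-1}y).$$
By (3), $\Psi$ has Lipschitz constants $M_0/\sigma$ and $M_{n-1}/\sigma$ in its two variables. So $\mathbb E\operatorname{osc}\Psi\to0$ for the times $1,k,n-1$.

Given $\omega$, the point $X_1$ is uniform and independent of $W$, and the maps $F_i$ are independent. Hence Proposition 5, averaged over $h$, gives
$$\mathbb E\int_{\mathcal A}\tilde p\le\mathbb E\int_{\mathcal A}p_n+\eta+o(1),\qquad\tilde p(x,y)=\int_{E_k}p_k(x,z)\,[S_{k,n}\chi_r(\cdot-z)](y)\,dz.$$

Replacing $\chi_r(\cdot-z)$ by $1_{E_k}\chi_r(\cdot-z)$ only decreases $\tilde p$. Apply Proposition 6 to the finitely many components $\Theta^kE$. By stationarity and dominated convergence in $z$,
$$\mathbb E\int\big\|S_{k,n}\big(1_{E_k}\chi_r(\cdot-z)\big)-m^{-1}P_r1_{E_k}(z)\,1_{E_n}\big\|_1\,dz\to0.$$
Since $\int p_k(x,z)\,dx=1$, it follows that $\tilde p(x,y)$ is bounded below, up to an $o(1)$ error in mean $L^1$ norm, by
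$$m^{-1}S_k^*(1_{E_k}P_r1_{E_k})(x)\,1_{E_n}(y).$$
By (12) and (4), this function is within $\eta+o(1)$ of $\pi$ in the same norm. Thus $\mathbb E\int_{\mathcal A}(\pi-p_n)\le2\eta+o(1)$. ∎

## 5. Before the cutoff, and the entropy

**Lemma 7.** If $\limsup\lambda_0n/N<1$, then $|X_{\pm n}-f_{0,\pm n}X_0|\to0$ in probability on $\{\lambda(\omega,X_0)\le\lambda_0\}$.

*Proof.* By symmetry, consider positive times. Choose $\varepsilon,c>0$ with
$$\limsup(\lambda_0+\varepsilon)n/N+3\Lambda c(2+3/\alpha)<1.$$
Put $x_j=f_{0,j\ell}X_0$ and $d_j=|X_{j\ell}-x_j|$. By invariance of $\mu$ and $\lambda$, w.h.p. on the given event, $\|Df_{j\ell,(j+1)\ell}(x_j)\|\le e^{(\lambda_0+\varepsilon)\ell}$ for every block.

As long as $d_j\le L^{-3/\alpha}$, Lemma 1 gives
$$d_{j+1}\le2e^{(\lambda_0+\varepsilon)\ell}d_j+L^2\sigma.$$
By induction and the choice of constants, $d_j\le3^je^{(\lambda_0+\varepsilon)j\ell}L^2\sigma\le L^{-3/\alpha}$ whenever $j\ell\le n$. After the last incomplete block, the distance is at most $L^{-2}+L^2\sigma\to0$. ∎

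**Proof of the first assertion of A(a).** By density, assume $\theta$ is continuous. Jensen's inequality, invariance of $Y$ and stationarity give
$$\mathbb E\|S_n\theta-U_n\theta\|_{L^2(Y_n)}^2\le\mathbf E\big[1_Y(\omega,X_0)\,|\theta(X_{-n})-\theta(f_{0,-n}X_0)|^2\big].$$
Apply Lemma 7 and let $\lambda_0\uparrow1/(2t)$. ∎

Write $Q(x)$ for the cell containing $x$. There are $e^{2N+O(1)}$ cells.

**Lemma 8.** Let $\lambda_0,\varepsilon>0$. For small $\sigma$, each cell $Q$ and each $n\geq0$, there is a union $V_n(\omega,Q)$ of at most $e^{\lambda_0n+\varepsilon N}$ cells such that, uniformly in $n$,
$$\mathbf P\big(\lambda(\omega,X_0)\le\lambda_0,\ X_n\notin V_n(\omega,Q(X_0))\big)\to0.$$

*Proof.* Choose $\varepsilon',c>0$ with $\varepsilon'T+18\Lambda c<\varepsilon$. Put $V_n=\emptyset$ if the bounds on $Df_{j,k}$ in Lemma 1 fail. Otherwise let $\delta=L^2\sigma$, and divide the torus into equal square *boxes* with side in $[\delta/2,\delta]$.

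Call a box $B$ *tame at step $j$* if $\|Df_{j\ell,(j+1)\ell}(z)\|\le e^{(\lambda_0+\varepsilon')\ell}$ for some $z\in B$. Linearising at $z$ makes an error of at most $L^3(2\delta)^{1+\alpha}\le\delta$ on $B$. The smaller singular value of the derivative is at most $1$. So the $\delta$-neighbourhood of $f_{j\ell,(j+1)\ell}(B)$ meets at most $Ce^{(\lambda_0+\varepsilon')\ell}$ boxes. Call these the *successors* of $B$.

By stationarity and Lemma 2, w.h.p. on $\{\lambda\le\lambda_0\}$, the box of $X_{j\ell}$ is tame at step $j$ for every $j$. By Lemma 1, $X_{(j+1)\ell}$ then lies in one of its successors.

Start from the boxes meeting $Q$ and follow successors of tame boxes for $J=\lfloor n/\ell\rfloor$ steps. This produces at most $C^{J+1}e^{(\lambda_0+\varepsilon')n}$ boxes. For each such box $B$, the $\delta$-neighbourhood of $f_{J\ell,n}(B)$ has diameter at most $4L^3\sigma$, so it meets $O(L^6)$ cells. Let $V_n$ be the union of these cells. Since $J$ is bounded, the required count follows. ∎

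**Proof of A(b) for $t\lambda_E<1$.** Apply Lemma 8 with $\lambda_0=\lambda_E$ and $\varepsilon<2-2t\lambda_E$. The set $V_n(\omega,Q(x))$ has area $o(1)$. Its mass under $p_n(x,\cdot)$ tends to one in $L^1(E,\mu)$. So the total variation distance tends to one. ∎

**Proof of A(c).** Put $\varrho=\min\{2t\lambda_E,2\}$ and
$$I=-\log\int_{Q(X_n)}p_n(X_0,y)\,dy,$$
so that $\mathrm{Ent}_n=\mathbf E_WI$. For every family $\mathcal V$ of cells determined by $(\omega,X_0)$,
$$\mathbf P_W\big(Q(X_n)\in\mathcal V,\ I>\log\#\mathcal V+s\big)\le e^{-s}.$$
Apply this to the family of all cells and to the family from Lemma 8. It shows that $I/N$ is uniformly integrable, and that $I/N\le\varrho+o(1)$ in probability on $E$.

For the lower bound, fix $\varepsilon>0$. Call a cell *heavy* if its mass under $p_n(X_0,\cdot)$ is at least $e^{-(\varrho-3\varepsilon)N}$. There are at most $e^{(\varrho-3\varepsilon)N}$ heavy cells. Set
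$$n'=\lceil(2-\varrho+\varepsilon)N/\lambda_E\rceil,\qquad V=\bigcup_{Q\text{ heavy}}V_{n'}(\tau^n\omega,Q).$$
The set $V$ depends only on $(\omega,X_0)$. It has $O(e^{(2-\varepsilon)N})$ cells, so its area tends to zero.

By Lemma 2, $X_n\in E_n$ w.h.p. on $E$. Stationarity and Lemma 8 therefore give
$$\mathbf P\big(X_0\in E_0,\ Q(X_n)\text{ heavy}\big)\le\mathbf P\big(X_0\in E_0,\ X_{n+n'}\in V\big)+o(1).$$
Since $\lim\lambda_E(n+n')/N\ge2+\varepsilon$, the right side tends to zero by A(b). Thus $I/N\to\varrho$ in probability on $E$, and hence in $L^1$. Now average over $W$ and use $|\log\kappa|\sim2N$. ∎

This completes the proof of Theorem A.

## 6. Proof of Theorem B

In this section $\|\cdot\|$ is the $L^2(\mathbb T^d)$ norm. The known bound loses a logarithm because it compares the diffusive and inviscid evolutions in steps of bounded length. We compare them on a whole block at once. The point is that, in Lagrangian coordinates, the evolution over a block is almost a positive self-adjoint operator.

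**Lemma 9.** Let $S=S_{s,s+\ell}$ and $U=U_{s,s+\ell}$, with $\ell\ge1$. There is a self-adjoint operator $0\le R\le1$ on $L^2$ such that
$$\|U^{-1}Sg-Rg\|\le e^{C_1\ell}\kappa^{(1+\alpha)/2}\|\nabla g\|\qquad(g\in H^1).$$
The constant $C_1$ depends only on $d$, $\alpha$ and the assumed regularity bound.

*Proof.* Let $w:[0,\ell]\to\mathbb R^d$ be continuous with $w(0)=0$, and let $|w|$ be its supremum norm. Let $\Phi^w$ be the noisy map from time $s$ to $s+\ell$, defined as in §2 with $w$ in place of $\sigma(W_{s+\cdot}-W_s)$. It preserves volume, and $\|D(\Phi^w)^{\pm1}\|_{C^\alpha}\le e^{C\ell}$.

Linearise along the noiseless orbit $(x_t)$ that starts from $x$ at time $s$. That is, let $V^w(x)$ be the value at time $\ell$ of the solution of
$$V_t=\int_0^t\nabla u(s+t',x_{t'})V_{t'}\,dt'+w(t),\quad\text{or}\quad V_{k+1}=Df_{s+k}(x_k)V_k+w(k+1)-w(k),$$
with $V_0=0$. Then $V^w$ is linear in $w$. Taylor's formula and Grönwall's inequality give
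$$\|\Phi^w-\Phi^0\|_\infty+\|V^w\|_{C^\alpha}\le e^{C\ell}|w|,\qquad\|\Phi^w-\Phi^0-V^w\|_\infty\le e^{C\ell}|w|^{1+\alpha}.$$

Put $\Xi^w=(\Phi^0)^{-1}\circ\Phi^w$ and $\zeta^w=(D\Phi^0)^{-1}V^w$. Then
$$\Xi^w=\mathrm{id}+\zeta^w+O(e^{C\ell}|w|^{1+\alpha}),\qquad\|\Xi^w-\mathrm{id}\|_\infty+\|\zeta^w\|_{C^\alpha}\le e^{C\ell}|w|.$$
By linearity of $\zeta^w$ in $w$, for any two paths $w_1,w_2$,
$$\|\Xi^{w_1-w_2}\circ\Xi^{w_2}-\Xi^{w_1}\|_\infty\le e^{C\ell}(|w_1|+|w_2|)^{1+\alpha}.$$
Compose on the left with the $e^{C\ell}$-Lipschitz map $(\Xi^{w_1-w_2})^{-1}$ and on the right with $(\Xi^{w_1})^{-1}$. After increasing $C$,
$$\|\Xi^{w_2}\circ(\Xi^{w_1})^{-1}-(\Xi^{w_1-w_2})^{-1}\|_\infty\le e^{C\ell}(|w_1|+|w_2|)^{1+\alpha}.\tag{13}$$

Now let $w_1,w_2$ be independent copies of $\sqrt\kappa\,W$. Their difference has the law of $\sqrt{2\kappa}\,W$, so
$$U^{-1}Sg=\mathbf E\big[g\circ(\Xi^{w_1-w_2})^{-1}\big].$$
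The operator $Bg=\mathbf E[g\circ\Xi^{w_2}]$ is a contraction of $L^2$. Set $R=B^*B$. Then $0\le R\le1$, and by volume preservation and independence,
$$Rg=\mathbf E\big[g\circ\Xi^{w_2}\circ(\Xi^{w_1})^{-1}\big].$$

For any two volume-preserving maps $\Phi,\Phi'$,
$$\|g\circ\Phi-g\circ\Phi'\|\le C\|\Phi-\Phi'\|_\infty\|\nabla g\|.\tag{14}$$
This follows from the $L^2$ boundedness of the maximal operator $\mathcal M$ and the standard inequality [H], valid for $x,y$ outside a null set,
$$|g(x)-g(y)|\le C|x-y|\big(\mathcal M|\nabla g|(x)+\mathcal M|\nabla g|(y)\big).$$
Combine (13) and (14) with $\mathbf E|w_i|^{1+\alpha}\le C(\kappa\ell)^{(1+\alpha)/2}$. ∎

**Proof of Theorem B.** Every solution satisfies
$$\|\nabla\theta_{k+1}\|\le C\kappa^{-1/2}\|\theta_k\|.\tag{15}$$
For maps this is heat smoothing. For flows it follows from $2\kappa\int_k^{k+1}\|\nabla\theta\|^2\le\|\theta_k\|^2$ and $\frac d{dt}\|\nabla\theta\|^2\le2\|\nabla u\|_\infty\|\nabla\theta\|^2$.

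Set
$$c=\frac\alpha{4C_1},\qquad\ell=\lfloor c|\log\kappa|\rfloor,\qquad J=\Big\lceil\frac2{c\gamma_0}\Big\rceil.$$
Let $s\le|\log\kappa|^2$ be an integer, and let $\theta_s$ have mean zero and norm one. Put
$$t_j=s+1+j\ell,\qquad g_j=\theta_{t_j},\qquad\delta=1-\|g_J\|^2.$$
By (15), $\|\nabla g_j\|\le C\kappa^{-1/2}$ for all $j$.

If $0\le R\le1$, then $(1-R)^2\le1-R^2$, so $\|Rg-g\|^2\le\|g\|^2-\|Rg\|^2$. The operators $U$ are unitary, so Lemma 9 gives
$$\|g_{j+1}-U_{t_j,t_{j+1}}g_j\|^2\le\|g_j\|^2-\|g_{j+1}\|^2+O(\kappa^{\alpha/4}).$$
By the triangle and Cauchy–Schwarz inequalities,
$$\|g_J-U_{t_0,t_J}g_0\|^2\le J\delta+o(1).$$

On the other hand, (2) gives
$$|\langle U_{t_0,t_J}g_0,g_J\rangle|\le C(2+s)^qe^{-\gamma_0J\ell}\kappa^{-1}\le C(2+s)^q\kappa=o(1).$$
Since $\|g_0\|^2\ge\|g_J\|^2=1-\delta$, it follows that
$$\|g_J-U_{t_0,t_J}g_0\|^2\ge2(1-\delta)-o(1).$$

Comparing the two bounds gives $\delta\ge1/(J+2)$ for small $\kappa$, uniformly in $\theta_s$ and $s$. Repeat this over $2(J+2)$ consecutive intervals of length $1+J\ell$. The squared norm falls by a factor of at least $e^2>4$, in total time $O(|\log\kappa|)$. If $q=0$, the restriction on $s$ is unnecessary. ∎
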